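\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\N}{\mathbb N}
\newcommand{\CP}{\mathbb{CP}}\newcommand{\Db}{\overline{\mathbb D}}
\newcommand{\acal}{\mathcal A}\newcommand{\ecal}{\mathcal E}
\newcommand{\ncal}{\mathcal N}\newcommand{\lcal}{\mathcal L}
\newcommand{\E}{\mathbf E}\newcommand{\ep}{\varepsilon}
\newcommand{\dbar}{\bar\partial}\newcommand{\La}{\Lambda}\newcommand{\al}{\alpha}
\renewcommand{\d}{\partial}\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Res}{\operatorname{Res}}\newcommand{\dist}{\operatorname{dist}}
\newtheorem{maintheo}{Theorem}\newtheorem{maincor}[maintheo]{Corollary}
\newtheorem{lem}{Lemma}[section]\newtheorem{prop}[lem]{Proposition}

\title[Orthogonal polynomials in several complex variables]
{Orthogonal polynomials in several complex variables
and their classically allowed regions}
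\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\phi$ be a smooth strongly convex function on $\C^m$, with no symmetry.
We obtain a complete asymptotic expansion of the individual Gram--Schmidt
polynomials $p_\al$ for the weight $e^{-N\phi}$. This is a version in several
variables of the theorem of Hedenmalm and Wennman. We show that $\phi$
determines a moment map $\mu$ whose fibers are Lagrangian tori, and that
$p_\al$ is a WKB state on $\mu^{-1}(\al/N)$. It follows that random
combinations of the $p_\al$ with $\al$ in a polytope $NP$ have a classically
allowed region $\mu^{-1}(P)$. At its boundary points, corners included, the mass
density has a complete expansion led by a Gaussian solid angle. When $P$ is a
simplex we also find the tunneling amplitude and the density of simultaneous
zeros in the forbidden region.
\end{abstract}

\maketitle
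\tableofcontents

\section*{Introduction}

Shiffman and Zelditch \cite{SZ} discovered that a random polynomial with Newton
polytope $NP$ keeps its mass in a \emph{classically allowed region}, the inverse
image of $P$ under the moment map. Their theory rests on a feature of
torus-invariant weights: the monomials are orthogonal, and $z^\al$ lives on the
fiber of the moment map over $\al/N$. For a general weight the monomials are not
orthogonal and no moment map is given. The object of this paper is to show that
this structure survives, to all orders in $N$, when invariance is replaced by
convexity.

We begin with the setting. A function $Q$ on $\C^k$ is \emph{strongly convex} if
$Q-c|z|^2$ is convex for some $c>0$.

\medskip\noindent\emph{Definition.} A weight $\phi$ on $\C^m$, together with a
volume form $dV$ and a number $T$, is \emph{admissible} in either of two cases.
\begin{itemize}
\item[(I)] $\phi$ is smooth and strongly convex, $dV$ is Lebesgue measure, and
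$T=\infty$.
\item[(II)] $\phi(z)=\min_{r>0}[R(rz,r)-2T\log r]$, where $0<T<\infty$ and $R$ is
a smooth strongly convex function on $\C^{m+1}$ with $R(e^{i\theta}w)=R(w)$.
Here $dV$ is any smooth volume form on $\CP^m$, and we take $NT\in\N$.
\end{itemize}
Case (II) describes K\"ahler metrics on $\CP^m$. The choice $R=|w|^2$ gives the
Fubini--Study weight of \cite{SZ}.
\medskip

We use the norm $\|f\|^2=\int|f|^2e^{-N\phi}dV$ on polynomials of degree at most
$NT$. Order the exponents $\al$ lexicographically by
$(|\al|,\ \al_1+\dots+\al_{m-1},\ \dots,\ \al_1)$. Let $p_\al$ be the orthonormal
polynomials, with positive leading coefficients, obtained from the monomials by
the Gram--Schmidt process. Put
\[
dd^c=\tfrac{i}{2\pi}\d\dbar,\qquad \omega=dd^c\phi,\qquad
\Delta=\{x\in(0,\infty)^m: x_1+\dots+x_m<T\}.
\]
Let $B_N\sim N^m(B_0+B_1N^{-1}+\cdots)$ be the local Bergman density series
\cite{Z,BBS}, so that $B_0\,dV=\omega^m/m!$. Our main result is the following.

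\begin{maintheo}\label{WKB}
Let $\phi$ be admissible. There are a dense open set $U\subset\C^m$ and a proper
submersion $\mu$ of $U$ onto $\Delta$, whose fibers $\La_x=\mu^{-1}(x)$ are
Lagrangian tori, with the following property. For every $l$,
\begin{equation}\label{wkb}
p_\al(z)=N^{m/4}e^{NS(z)}\sum_{j<l}N^{-j}a_j(z)+O(N^{m/4-l})\,e^{N\phi(z)/2},
\end{equation}
uniformly for $z\in\C^m$ and for $x=\al/N$ in compact subsets of $\Delta$.
Moreover:
\begin{enumerate}
\item[(a)] The $a_j$ are smooth and supported near $\La_x$. The phase $S$ is a
smooth multivalued function near $\La_x$, and $e^{NS}$ is single valued. The forms
$\dbar S$ and $\dbar a_j$ vanish to infinite order on $\La_x$, and
$\phi-2\Re S\asymp\dist(\cdot,\La_x)^2$. The functions $\Re S$ and $a_j$ depend
smoothly on $x$.
\item[(b)] On $\La_x$ we have $|a_0|^2=(2\pi)^{-m/2}(\det\Gamma)^{-1/2}B_0$,
where $\Gamma_{ij}$ is the inner product of $\d\mu_i$ and $\d\mu_j$ for the Levi
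form of $\phi$. The argument of $a_0$ is obtained from $m$ successive Szeg\H o
functions on holomorphic discs (\S\ref{s-induction}).
\item[(c)] The leading coefficient of $p_\al$ has an expansion
$N^{m/4}e^{N\mathfrak c(x)/2}(k_0(x)+k_1(x)N^{-1}+\cdots)$, with $\mathfrak c$
and the $k_j$ smooth on $\Delta$ and $k_0>0$.
\end{enumerate}
\end{maintheo}

Thus every strongly convex function carries a completely integrable system, which
the Gram--Schmidt process quantizes. The flows of this system need not be
holomorphic, and $\mu$ is built from a global boundary value problem.

We can now prescribe a polytope. For a compact convex set $P\subset\overline\Delta$,
consider $f=\sum_{\al\in NP}\lambda_\al p_\al$ with independent standard complex
Gaussian coefficients. Its expected mass density is
\[
\Pi_{NP}(z)=\sum_{\al\in NP}|p_\al(z)|^2e^{-N\phi(z)} .
\]
The polytope constrains the leading exponents of the basis. If $\phi$ and $dV$ are
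torus invariant, we get exactly the polynomials with Newton polytope in $NP$. The
same holds for every $\phi$ if $P=t\Sigma$ is a dilate of the standard simplex.
Let $\ncal_z$ be the centered Gaussian measure on $\R^m$ with covariance
$\Gamma(z)$.

\begin{maintheo}\label{MASS}
Let $\phi$ be admissible.
\begin{enumerate}
\item[(i)] Locally uniformly on $U$,
\[
\Pi_{NP}(z)=N^mB_0(z)\Big[\ncal_z\big(\sqrt N(P-\mu(z))\big)+O(N^{-1/2})\Big].
\]
\item[(ii)] $\Pi_{NP}=B_N+O(N^{-\infty})$ on the allowed region
$\mu^{-1}(P^\circ)$, and $\Pi_{NP}=O(N^{-\infty})$ on $U\setminus\mu^{-1}(P)$.
Both estimates hold locally uniformly with all derivatives.
\item[(iii)] Let $P$ be a rational polytope, and let $N$ run through integers for
which $NP$ is a lattice polytope. If $z\in U$ and $\mu(z)\in\d P$, then
\[
\Pi_{NP}(z)\sim N^m(e_0+e_1N^{-1/2}+e_2N^{-1}+\cdots),\qquad
e_0=B_0(z)\,\ncal_z(C),
\]
where $C$ is the tangent cone of $P$ at $\mu(z)$.
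\end{enumerate}
\end{maintheo}

The existence of expansions at transition points was left open in
\cite[\S3.2.4]{SZ}. Part (iii) supplies them on the boundary of the allowed region.

For the simplex we can follow the mass far into the forbidden region. The closed
allowed region $\acal_t$ of $t\Sigma$ is a smooth ball. Its complement in $\CP^m$
is foliated by holomorphic discs $\{|\tau|<1\}$ centered at infinity. They are the
leaves of the equilibrium form $\omega_t=\omega-dd^cb_t$, where the decay rate
$b_t$ is positive off $\acal_t$ (\S\ref{s-leaves}). The holonomy of the foliation
has the form $a\mapsto a+\sigma(\tau)\bar a$, where $\sigma$ is a holomorphic map
from the leaf to the Siegel disc (Lemma~\ref{normal}). Put
$D=\det(I-\sigma\bar\sigma)$.

\begin{maintheo}\label{TUNNEL}
Let $\phi$ be admissible, $0<t<T$ and $Nt\in\N$. On compact subsets of
$\C^m\setminus\acal_t$ there is a $C^\infty$ asymptotic expansion
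\[
\Pi_{Nt\Sigma}\sim N^{m-\frac12}e^{-Nb_t}(c_0+c_1N^{-1}+\cdots),\qquad
c_0=\frac{1}{2\pi|\mathcal O(\tau)|^2\,(1-|\tau|^2)\sqrt D},
\]
where $\mathcal O$ is the Szeg\H o function on the leaf defined in
Proposition~\ref{beam}.
\end{maintheo}

\begin{maincor}\label{ZEROS}
Let $f_1,\dots,f_k$ be independent random polynomials as above, with $k\le m$.
\begin{enumerate}
\item[(i)] Locally uniformly on $\mu^{-1}(P^\circ)$, the expected zero current is
\[
\E Z_{f_1,\dots,f_k}=(N\omega+dd^c\log B_N)^k+O(N^{-\infty}).
\]
Also $\int_{\mu^{-1}(P)}\omega^m=m!\operatorname{Vol}(P)$, the Kouchnirenko number.
\item[(ii)] If $P=t\Sigma$ as in Theorem~\ref{TUNNEL}, then locally uniformly off
$\acal_t$,
\[
\E Z_{f_1,\dots,f_m}=mN^{m-1}\,\omega_t^{m-1}\wedge
dd^c\log\frac1{(1-|\tau|^2)\sqrt D}+O(N^{m-2}).
\]
\end{enumerate}
\end{maincor}

So the simultaneous zeros that tunnel are distributed along each leaf by the
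Poincar\'e area plus an area pulled back from the Siegel disc. The second term is
invisible for invariant weights. An example where it is present is given in
\S\ref{s-examples}.

The proof of Theorem~\ref{WKB} is an induction on the dimension. Convexity
produces the foliation by discs, and it passes to the symplectic reduction of
$\d\acal_t$, which is the hyperplane at infinity. This reduction is of type (II),
and iterating it defines $\mu$. The analytic step is to show that the polynomial
representing evaluation at a point at infinity is a Gaussian beam along the whole
leaf through that point. It follows that taking the top homogeneous part is
unitary up to $O(N^{-\infty})$. Hence $p_\al$ is a superposition of beams, weighted
by an orthogonal polynomial in one variable fewer.

We close with the relation to earlier work. For $m=1$, the expansion is due to
Hedenmalm and Wennman \cite{HW}, who assume analyticity and a smooth Jordan
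boundary instead of convexity. As in their work, we determine coefficients by
scalar Riemann--Hilbert problems. Planar exterior asymptotics of the kernel are in
\cite{AC}, and planar droplets of convex potentials are studied in \cite{HM}.

For $m>1$, Berman \cite{Be} found the limit density, the exponential rate and the
bulk expansion for the simplex. The function $-\mathfrak c$ is the Chebyshev
transform of Witt Nystr\"om \cite{W}, which gives leading coefficients to a factor
$e^{o(N)}$. The finer results known to us assume a symmetry or a product structure
\cite{SZ,STZ,PS,RS,Mo}, or start from given Toeplitz operators \cite{Ch,ZZ}.

Our use of discs follows Lempert \cite{Le} and Donaldson \cite{Do}; for convex
boundary data see \cite{BCKR}. The idea of extracting a Hamiltonian circle action
from such discs, and the envelope by a Legendre transform, is due to Ross and Witt
Nystr\"om \cite{RW}. Proposition~\ref{unitary} is related to Finski's asymptotic
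isometry for jets of fixed order \cite{Fi}.

Two things are not done here. We give no expansion of $p_\al$ when $\al/N$
approaches $\d\Delta$. For a general $P$ we prove rapid decay in the forbidden
region, without an exponential rate.

\section{Holomorphic discs and the moment map}

We write $a\cdot b=\sum a_ib_i$ and $\d Q=(\d Q/\d z_i)$. The functions that are
smooth on the closed unit disc $\Db$ and holomorphic inside form the algebra
$A^\infty$. Throughout, $n=m-1$. All constructions depend smoothly on any
parameters in the data.

\subsection{Discs attached to a convex function}

Given $J\subset\{1,\dots,k\}$, let $\tau*z$ denote $z\in\C^k$ with the coordinates
in $J$ multiplied by $\tau$.

\begin{lem}\label{discs}
Let $Q$ be smooth and strongly convex on $\C^k$, with minimum $Q(0)=0$. For each
$v\in\C^k$ there is a unique pair $w_v,\eta_v\in(A^\infty)^k$ such that
\[
w_v(0)=v,\qquad \tau*\eta_v(\tau)=\d Q(\tau^{-1}*w_v(\tau))\quad(|\tau|=1).
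\]
The pair is smooth in $v$, and $v\mapsto w_v(\tau)$ is a diffeomorphism of $\C^k$
for each $\tau\in\Db$.

Let $\Phi^Q$ be the function on $\Db\times\C^k$ that is harmonic along the graphs
of the $w_v$ and equals $Q(\tau^{-1}*w)$ for $|\tau|=1$. Then $\Phi^Q$ is strongly
convex in $w$, and $\d\Phi^Q$ is holomorphic along each graph.
\end{lem}

\begin{proof}
Put $z=\tau^{-1}*w$ and $\xi=\tau*\eta$. For $v=0$ the zero pair is a solution.

\emph{Uniqueness and injectivity.} Any two solutions satisfy
\begin{equation}\label{mono}
\Re\,(w-\tilde w)\cdot(\eta-\tilde\eta)\ge c|w-\tilde w|^2
\end{equation}
on the circle. The left side is harmonic and the right side is subharmonic, so
\eqref{mono} holds on $\Db$. If $w(0)=\tilde w(0)$, the mean value property gives
$w=\tilde w$. Otherwise the left side is positive in the open disc. An equality
$w=\tilde w$ at a boundary point would give it a zero of second order there,
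contrary to Hopf's lemma. So distinct solutions have disjoint graphs. The same
argument for the linearized equation shows that a nonzero infinitesimal variation
of $w$ vanishes nowhere on $\Db$.

\emph{Estimates.} For $a\in\C^k$, convexity and $Q\ge0$ give
$2\Re\eta\cdot(a-w)\le Q(\tau^{-1}*a)$ on the circle. Apply the maximum principle
and choose $a$ with $|a-w(\tau)|=1$. We obtain
\begin{equation}\label{eta}
2|\eta(\tau)|\le\max\{Q(a):|a|\le|w(\tau)|+1\}\qquad(\tau\in\Db).
\end{equation}
Let $h=\sum_{i\in J}v_i\eta_i(0)$. Taking the means of $z\cdot\xi$ and of
$\d_\theta z\cdot\d_\theta\xi$ over the circle gives, in $L^2(d\theta/2\pi)$,
\begin{equation}\label{H1}
c\|z\|^2\le\Re v\cdot\eta(0),\qquad c\|\d_\theta z\|^2\le\Re h .
\end{equation}
Thus $z$ is bounded in $H^1$, hence uniformly, when $v$ is bounded.

\emph{Existence.} Let $Y$ be the space of loops whose coordinates in $J$ have only
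Fourier modes $\ge0$ and whose other coordinates have only modes $\ge1$. The
equation says that $z-\tau^{-1}*v\in Y$ and $\overline{\d Q(z)}\perp Y$.
Differentiation gives
\[
\d_\theta^s\overline{\d Q(z)}=M\d^s_\theta z+R_s,
\]
where $M\ge c$ is half the real Hessian and $R_s$ involves lower derivatives.
Pairing with $\d_\theta^s(z-\tau^{-1}*v)$ yields
$\|\d_\theta^sz\|\le C(1+\|R_s\|)$. For $s=2$ we have
\[
\|R_2\|\le C\|\d_\theta z\|_{L^4}^2
\le C\|\d_\theta z\|^{3/2}\|\d_\theta^2z\|^{1/2},
\]
which can be absorbed. For $s\ge3$, $\|R_s\|$ is controlled by
$\|z\|_{H^{s-1}}$. So solutions are bounded in every $H^s$ when $v$ is bounded.

The linearized operator is the compression of $M$ to $Y$. It is coercive in $L^2$,
and by differentiation it is bounded below in $H^s$. Deforming $M$ linearly to $I$
shows that it is invertible there. For each $s\ge2$, the set of $v$ admitting an
$H^s$ solution is therefore open and closed, so it is $\C^k$. Uniqueness and the
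implicit function theorem give smoothness.

\emph{Surjectivity.} The map $v\mapsto w_v(\tau_0)$ is an injective immersion, so
it suffices to show that it is proper. If $|\tau_0|<1$, Harnack's inequality and
\eqref{mono} give
$\Re w\cdot\eta(\tau_0)\ge\frac c2(1-|\tau_0|)|v|^2$. Properness then follows from
\eqref{eta}.

Let $|\tau_0|=1$, and put $z_0=z(\tau_0)$, $\xi_0=\d Q(z_0)$ and
$K=1+|\xi_0|^2/c$. Since $\log x\le x-1$,
\[
Q_0(z):=Q(z_0)+K\log|1+\xi_0\cdot(z-z_0)/K|^2\le Q(z)\qquad(z\in\C^k).
\]
Let $u$ be the Poisson extension of $Q(z(e^{i\theta}))$. The function
$\xi\cdot\tau z'$ is holomorphic with value $-h$ at $0$, and
$\d_\theta u=2\Re(i\xi\cdot\tau z')$ on the circle. Hence $h$ is real and
$\tau\d_\tau u=\xi\cdot\tau z'+h$.

The function $u-Q_0(z(\tau))-K\log|\tau|^2$ is superharmonic and nonnegative, and
it vanishes at $\tau_0$. Its radial derivative there is $2(h-K)$, so $h\le K$. By
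\eqref{H1}, the loop $z$, and with it $v$, is bounded in terms of $z_0$.

\emph{The function $\Phi^Q$.} Varying $v$ in the Poisson integral gives
$\d_w\Phi^Q=\eta$. Then $\d_\tau\Phi^Q=\d_\tau u-\eta\cdot w'$ is also holomorphic
along the graph. Strong convexity is \eqref{mono}.
\end{proof}

We shall use a standard property of the Legendre transform. Let $F$ be circle
invariant, and let $F_t(x)$ be a nondegenerate critical value of
$\rho\mapsto F(e^{\rho/2}x)-t\rho$. At points where the critical point is $\rho=0$,
implicit differentiation gives $\d F_t=\d F$. It also shows that the Levi form of
$F_t$ is the Schur complement of that of $F$ with respect to the Euler vector field.

\begin{lem}\label{ray}
For admissible $\phi$ there are a smooth function $\Phi$ on $\Db\times\C^m$ and a
smooth family $w_v\in(A^\infty)^m$, with $w_v(0)=v$, such that:
\begin{enumerate}
\item[(a)] $\Phi(\tau,w)=\phi(w/\tau)$ for $|\tau|=1$. Both $\Phi$ and the family
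of graphs are invariant under $(\tau,w)\mapsto e^{i\theta}(\tau,w)$.
\item[(b)] Each map $v\mapsto w_v(\tau)$ is a diffeomorphism of $\C^m$.
\item[(c)] $\Phi$ is strictly plurisubharmonic in $w$, and $\d\Phi$ is holomorphic
along the graphs.
\item[(d)] $H=\tau\d_\tau\Phi+w\cdot\d_w\Phi$ restricts to a proper map
$\{0\}\times\C^m\to[0,T)$.
\item[(e)] For $0<t<T$, the weight
$\phi'_t(y)=\min_{r>0}[\Phi(0,ry,r)-2t\log r]$ on $\C^n$ is of type \emph{(II)},
with $t$ in place of $T$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (I), translate the minimum to $0$ and take $J=\{1,\dots,m\}$ in
Lemma~\ref{discs}. Invariance follows from uniqueness, and (d) from strong
convexity. In (e), take $R=\Phi(0,\cdot)$.

In case (II), apply Lemma~\ref{discs} to $R$ on $\C^{m+1}$ with
$J=\{1,\dots,m\}$, and put
\[
\Phi(\tau,w)=\min_{r>0}[\Phi^R(\tau,rw,r)-2T\log r].
\]
By uniqueness, $\Phi^R$ and its discs inherit the circle symmetry of $R$. The
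function $w\cdot\d_w\Phi^R$ is real and holomorphic along each graph, so it is
constant there. Its level set at $T$ meets each ray once. If $v_{m+1}=0$, the
constant disc $w\equiv v$ is a solution.

The diffeomorphisms of Lemma~\ref{discs} therefore preserve the level $T$ and the
hyperplane $w_{m+1}=0$. They descend to diffeomorphisms of the affine part $\C^m$
of the circle quotient. This gives (a) and (b), and the Legendre property gives (c).

The function $\Phi^R(0,\cdot)$ is also invariant under rotation of the last
coordinate. On the compact level set we have $H=T-w_{m+1}\d_{m+1}\Phi^R$, and the
subtracted term is positive unless $w_{m+1}=0$. This proves (d).

For (e), take $R'(w)=\min_{r>0}[\Phi^R(0,w,r)-2(T-t)\log r]$. This function is
smooth and circle invariant. It is strongly convex because it is a partial minimum
of a strongly convex function.
\end{proof}

\subsection{The forbidden region of a simplex}\label{s-leaves}

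The function $H$ is real, hence constant along the graphs. By (c), $\Phi$ is
plurisubharmonic, and the kernel of its Levi form is tangent to the graphs.

Write $\d_\rho$ for the derivative along $\rho\mapsto e^{\rho/2}(\tau,w)$, so that
$H=\d_\rho\Phi$. If $\d_\rho^2\Phi=0$ at a point, the Euler field is in the kernel
and $dH=0$ there. Then $dH=0$ along the whole graph, which forces $v=0$. So
$\d_\rho^2\Phi>0$ wherever $H>0$.

Regard $\hat z=(\tau,w)$ as homogeneous coordinates on $\CP^m$, with
$E=\{\tau=0\}$ the hyperplane at infinity. For $0<t<T$ put
\[
\phi_t(\hat z)=\min_{e^\rho|\tau|^2\le1}[\Phi(e^{\rho/2}\hat z)-t\rho],\qquad
b_t(z)=\phi(z)-\phi_t(1,z).
\]
Then $\phi_t(\lambda\hat z)=\phi_t(\hat z)+t\log|\lambda|^2$. We read off three
facts.

\begin{enumerate}
\item[(F1)] The set $\acal_t=\{b_t=0\}=\{H(1,z)\le t\}$ is a smooth ball, since it
is diffeomorphic to the star-shaped set $\{H(0,v)\le t\}$. Let
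$\Omega_t=\CP^m\setminus\acal_t$. The map $\{H=t\}/S^1\to\overline\Omega_t$ is a
diffeomorphism. So $\overline\Omega_t$ is a smooth disc bundle
$\pi_t:\overline\Omega_t\to E$. Its fibers, the \emph{leaves}, are the discs
$\tau\mapsto[\tau:w_v(\tau)]$ with $H(0,v)=t$.
\item[(F2)] The function $\phi_t$ is $C^1$ and plurisubharmonic. Over
$\overline\Omega_t$ it is smooth up to the boundary, jointly with $t$. There
$\omega_t=dd^c\phi_t$ has rank $n$, and its kernel is tangent to the leaves. Thus
$\omega_t=\pi_t^*(\omega_t|_E)$.
\item[(F3)] In terms of the leaf parameter, $\d_tb_t=\log|\tau|^2$ and
$b_t=\int_{\log|\tau|^2}^0|\rho|\,\d_\rho^2\Phi\,d\rho$. So near $\d\Omega_t$ we
have $b_t=\beta^2$ on $\Omega_t$, where $\beta$ is a smooth defining function that
is positive on $\Omega_t$.
\end{enumerate}

\subsection{The moment map}

We define $U$ and $\mu$ by induction, the case $m=0$ being trivial. Let $U'_t$ and
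$\mu'_t$ belong to the weight $\phi'_t(y)=\phi_t(0,y,1)$ on $\C^n\subset E$. A
point $z$ lies in $U$ if $t=H(1,z)>0$ and $y=\pi_t(z)\in U'_t$. We then put
\[
\mu(z)=\big(x',\ t-x'_1-\dots-x'_n\big),\qquad x'=\mu'_t(y).
\]
By induction, $U$ is open and dense and $\mu$ is a proper submersion onto $\Delta$.
The fiber $\La_x$ is the union of the boundary circles of the leaves over
$\La'_{x'}$.

On $\d\acal_t$, the form $\omega-\omega_t=2\,d\beta\wedge d^c\beta$ pulls back to
zero. By (F2), $\La_x$ is therefore Lagrangian. It is compact and connected, so it
is a torus by the Arnold--Liouville theorem.

\section{Szeg\H o kernels along the leaves}

In this section $d\in\N$, and $t=d/N$ ranges over a compact subset of $(0,T)$. All
estimates are uniform in $t$ and in compact families of data. \emph{Negligible}
means $O(N^{-\infty})$. In an error $O(N^{C-cl})$, the numbers $C,c>0$ do not
depend on $l$.

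We identify polynomials of degree at most $d$ with homogeneous functions of degree
$d$ on $\C^{m+1}$. For such a function, holomorphic or not, we put
$|f|_t=|f|e^{-N\phi_t/2}$, which is a function on $\CP^m$. Then
$\|f\|^2=\int|f|_t^2e^{-Nb_t}dV\le C\sup|f|_t^2$.

\begin{lem}\label{basic}
\emph{(a)} For holomorphic $f$, $\sup|f|_t\le CN^m\|f\|$.

\emph{(b)} For smooth $g$ there is a holomorphic $f$ with
$\sup|f-g|_t\le CN^m\sup|\dbar g|_t$.

\emph{(c)} $\Pi_{d\Sigma}-B_N$ is negligible on compact subsets of
$\acal_t^\circ$. In case \emph{(II)}, $\Pi_{NT\Sigma}-B_N$ is negligible everywhere.
\end{lem}

\begin{proof}
On $\acal_t$, (a) is the sub-mean value inequality on balls of radius $1/N$. It
extends to $\Omega_t$ because $\log|f|_t$ is subharmonic on the leaves.

The weight $\phi_t$ is plurisubharmonic, and $\CP^m$ has positive Ricci curvature.
The H\"ormander--Demailly estimate \cite{De} therefore solves $\dbar u=\dbar g$ with
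$\int|u|_t^2\le C\int|\dbar g|_t^2$, for the Fubini--Study metric and volume. Since
$\phi_t$ is locally Lipschitz, interior estimates on balls of radius $1/N$ give (b).

For (c), we use the local kernels of \cite{BBS}. After a cutoff to a small ball,
they reproduce values and are holomorphic up to arbitrarily high powers of $1/N$,
and their diagonal expansion is $B_N$. Correcting them by (b) proves the first
statement. The second is the usual expansion on a compact manifold \cite{Z,BBS}.
\end{proof}

\subsection{A normal form near a leaf}

Fix $y\in E$, and take affine coordinates $y_1,\dots,y_n$ on $E$ in which
$\omega_t=dd^c|y|^2$ at that point. Parametrize the nearby leaves smoothly by
$u(\tau,y)=(\tau,w_{v(y)}(\tau))$, and put
\[
\Psi(\tau,\zeta)=u(\tau,y)+\sum_j\zeta_j\frac{\d u}{\d y_j}(\tau,y),
\qquad\zeta\in\C^n .
\]
The holonomy from $y$ to a point of the leaf preserves $\omega_t$. Its complex
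linear and antilinear parts $T'$ and $T''$ thus satisfy
$|T'a|^2-|T''a|^2=|a|^2$, so $T'$ is invertible. Hence $(\tau,\zeta)$ are
coordinates on $\CP^m$ near the leaf, holomorphic for $|\tau|<1$. To first order in
$a$, the leaf through $y+a$ is the graph
\[
\zeta=Z_a(\tau)=a+\sigma(\tau)\bar a,\qquad
\sigma\in(A^\infty)^{n\times n},\quad\sigma(0)=0 .
\]

We extend all functions in $A^\infty$, and $\Psi$ with them, smoothly past
$|\tau|=1$ by a fixed linear extension operator. Their $\dbar$ then vanishes to
infinite order on the circle. Let $\tilde\phi_t$ equal $\phi_t$ over $\Omega_t$,
and continue it smoothly across the boundary by $\phi-\beta^2$.

\begin{lem}\label{normal}
The matrix $\sigma$ is symmetric, and $\|\sigma\|<1$. There is a polynomial $\psi$
of degree two in $\zeta$, with coefficients in $A^\infty$, such that
$q=\tilde\phi_t\circ\Psi-2\Re\psi$ equals $q_\tau(\zeta)+O(|\zeta|^3)$ for
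$|\tau|\le1$. Here $q_\tau$ is the positive definite real quadratic form with
\begin{equation}\label{qtau}
\d_\zeta q_\tau(Z_a)=\bar a,\qquad q_\tau(Z_a)=|a|^2+\Re\bar a\cdot\sigma\bar a .
\end{equation}
\end{lem}

\begin{proof}
By (F2), $\d\phi_t$ is holomorphic along the leaves. So the terms of degree $0$ and
$1$ in $\zeta$ can be removed by a suitable $\psi$. Let $q_\tau$ be the remaining
quadratic part. Differentiating from leaf to leaf shows that
\[
\Xi_a:=\d_\zeta q_\tau(Z_a)=A(\tau)a+B(\tau)\bar a
\]
is holomorphic in $\tau$.

The expression $\Re Z_a\cdot\Xi_b$ is the symmetric bilinear form of $q_\tau$. Hence
$Z_a\cdot\Xi_b-Z_b\cdot\Xi_a$ is purely imaginary. It is also holomorphic, so it
equals its value $a\cdot\bar b-b\cdot\bar a$ at $\tau=0$.

The terms that are complex bilinear in $(a,b)$ show that $A$ is symmetric. Adding
$\frac12\zeta\cdot A\zeta$ to $\psi$, we may assume $A=0$. The remaining terms give
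$B=I$ and $\sigma^T=\sigma$, which proves \eqref{qtau}.

If $\sigma$ had a singular value $1$, the Takagi factorization would give $a\ne0$
with $Z_a=0$. This is impossible, because holonomy is invertible. Since
$\sigma(0)=0$, we get $\|\sigma\|<1$.
\end{proof}

For $\hat z=\lambda\Psi(\tau,\zeta)$ put
$\psi(\hat z,y)=t\log\lambda+\psi(\tau,\zeta)$. Then $e^{N\psi(\cdot,y)}$ is
homogeneous of degree $d$, and $q(z,y)=\tilde\phi_t(\hat z)-2\Re\psi(\hat z,y)$. We
choose $\psi$ locally smoothly in $(t,y)$.

Since $q$ vanishes to second order when $z$ is on the leaf through $y$, the
derivative $d_y\psi(\hat z,y)$ is purely imaginary on that leaf. It is also
holomorphic along the leaf. Therefore
\begin{equation}\label{stationary}
d_y\psi(\hat z,y)\ \text{ is constant as $z$ moves along the leaf through $y$.}
\end{equation}

Let $\gamma_\tau=\pi^{-n}D^{-1/2}e^{-q_\tau}$, where $D=\det(I-\sigma\bar\sigma)$.
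This is a probability density. By \eqref{qtau},
$\zeta\gamma_\tau=-(\d_{\bar\zeta}+\sigma\d_\zeta)\gamma_\tau$, and so
\[
\int e^{a\cdot\zeta+b\cdot\bar\zeta}\gamma_\tau\,d\zeta
=\exp\big(\tfrac12a\cdot\sigma a+a\cdot b+\tfrac12b\cdot\bar\sigma b\big).
\]
Define polynomials $h_\nu(\tau,\zeta)$, with coefficients in $A^\infty$, by
$\sum h_\nu a^\nu/\nu!=e^{a\cdot\zeta-\frac12a\cdot\sigma a}$. The last formula gives
\begin{equation}\label{hermite}
\int h_\nu\bar h_{\nu'}\gamma_\tau=\int(\d_\zeta^{\nu'}h_\nu)\gamma_\tau
=\nu!\,\delta_{\nu\nu'},\qquad
\d_{\bar\tau}\gamma_\tau=
\tfrac12\,\d_{\bar\zeta}\cdot\overline{\sigma'}\,\d_{\bar\zeta}\gamma_\tau .
\end{equation}

Let $W$ be a polynomial in $(\zeta,\bar\zeta)$ times $\gamma_\tau$. Then $W$ is a
constant coefficient differential operator applied to $\gamma_\tau$. By
\eqref{hermite},
\begin{equation}\label{reduce}
W\equiv\sum_\nu W^\nu(-\d_\zeta)^\nu\gamma_\tau,\qquad
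W^\nu=\frac1{\nu!}\int h_\nu W\,d\zeta,
\end{equation}
modulo $\bar\zeta$-derivatives of functions of the same kind.

\subsection{Evaluation at a point at infinity}

Let $g_y$ be the polynomial of degree at most $d$ such that
\[
\langle f,g_y\rangle=f(\hat y)e^{-N\psi(\hat y,y)}\qquad(\deg f\le d).
\]
It lies in $\ecal_d=\operatorname{span}\{p_\al:|\al|=d\}$, because polynomials of
lower degree vanish on $E$. We use three scales:
\[
\ep=N^{-1/2}\ll\varrho=N^{-9/20}\ll\delta=N^{-2/5}.
\]
Note that $N\varrho^2=N^{1/10}$, while $N\varrho^3$ and $N\delta\varrho^2$ tend to
$0$. Let $\chi=\chi_1(|\zeta|/\varrho)\chi_1(\log|\tau|/\varrho)$, where $\chi_1$ is
smooth, equal to $1$ on $(-\infty,\frac12]$ and equal to $0$ on $[1,\infty)$.

\begin{prop}\label{beam}
There are polynomials $G_j(\tau,\zeta)$ in $\zeta$, of parity $(-1)^j$ and with
coefficients in $A^\infty$ depending smoothly on $(t,y)$, such that
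\begin{equation}\label{gy}
g_y=N^{m-\frac12}\,\chi\,e^{N\psi}\sum_{j<l}\ep^jG_j(\tau,\zeta/\ep)+O(N^{C-cl})
\end{equation}
in the norm $\sup|\cdot|_t$. We have
$G_0=1/(2\pi\mathcal O(0)\mathcal O(\tau))$. Here $\mathcal O\in A^\infty$ has no
zeros, $\mathcal O(0)>0$, and $|\mathcal O|^2$ is the function $\varpi$ of
\eqref{varpi} on the circle.
\end{prop}

\begin{proof}
Near the circle write $\tau=e^{r+i\theta}$ and $dV=\mathcal J\,d\theta\,dr\,d\zeta$.
We abbreviate $q_{e^{i\theta}}$ to $q_\theta$, and likewise for $\gamma$. Let
$\ell_\theta(r,\zeta)$ be the linear part of $\beta$. By (F1),
$\d_r\ell_\theta<0$. We have
\[
q+\beta^2=q_\theta(\zeta)+\ell_\theta(r,\zeta)^2+O(|r|^3+|\zeta|^3),
\]
and the quadratic part is positive definite. Put
\begin{equation}\label{varpi}
\varpi(\theta)=\mathcal J(\theta,0,0)\iint e^{-q_\theta-\ell_\theta^2}\,dr\,d\zeta .
\end{equation}

\emph{Step 1: the coefficients.} Replace $(r,\zeta)$ by $(\ep r,\ep\zeta)$ and
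expand formally:
\[
N^{m-\frac12}\,\overline{\textstyle\sum\ep^jG_j}\;e^{-N(q+\beta^2)}dV
\sim\sum\ep^jU_j\,d\theta\,dr\,d\zeta .
\]
Each $U_j$ is a polynomial in $(r,\zeta,\bar\zeta)$ times
$e^{-q_\theta-\ell_\theta^2}$. Put
\[
W_j(\theta,\zeta)=\sum_{k\le j}\frac1{k!}\int(ir\d_\theta)^kU_{j-k}\,dr .
\]
This is a polynomial times $\gamma_\theta$. It equals $\varpi\bar G_j\gamma_\theta$
plus terms determined by $G_0,\dots,G_{j-1}$. If $G_j=\sum G_j^\nu h_\nu$, then by
\eqref{hermite}
\[
W_j^\nu=|\mathcal O|^2\,\overline{G_j^\nu}+k_j^\nu,
\]
where the $k_j^\nu$ are known smooth functions and only finitely many are nonzero.

The stated $G_0$ gives $W_0^0=\mathcal O/(2\pi\mathcal O(0))$, and $W_0^\nu=0$ for
$\nu\ne0$. For $j\ge1$, let $-\overline{\mathcal OG_j^\nu}$ be the part of the
Fourier series of $k_j^\nu/\mathcal O$ with modes $\le0$. Then $G_j^\nu\in A^\infty$,
and
\begin{equation}\label{RH}
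W_j^\nu\in A^\infty,\qquad W_0^0(0)=\tfrac1{2\pi},\qquad
W_j^\nu(0)=0\ \text{ otherwise.}
\end{equation}
The parity follows by induction from the symmetry
$(\ep,r,\zeta)\mapsto-(\ep,r,\zeta)$.

\emph{Step 2: the model identity.} Put $M=\varrho/\ep$. Suppose that $F$ is
holomorphic near $\Db\times\{|\zeta|\le2M\}$, and that
$|F|\le N^{C'}e^{q_\tau(\zeta)/2}$ there for some $C'$. We claim that
\begin{equation}\label{model}
\int_0^{2\pi}\!\!\int_{|\zeta|\le M}F(e^{i\theta},\zeta)\,W_j\,d\zeta\,d\theta
=\delta_{j0}F(0,0)+O(N^{-\infty}).
\end{equation}
Let $L_\nu(\tau)=\int_{|\zeta|\le M}\d_\zeta^\nu F\,\gamma_\tau\,d\zeta$. By the
Cauchy estimates, boundary terms at $|\zeta|=M$ are negligible. So \eqref{reduce}
turns the left side into $\sum_\nu\int W_j^\nu L_\nu\,d\theta$.

By the last identity in \eqref{hermite}, $\d_{\bar\tau}L_\nu$ is negligible. Since
$\gamma_0$ is radial, $L_0(0)-F(0,0)$ is negligible too. The Cauchy--Green formula
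and \eqref{RH} now give \eqref{model}.

\emph{Step 3: the reproducing property.} Let $g$ be the main term of \eqref{gy},
and let $\|f\|=1$. Write $f=Fe^{N\psi}$. By Lemma~\ref{basic}(a),
\begin{equation}\label{Fbound}
|F|\le CN^me^{N(q+\beta_-^2)/2},\qquad\beta_-=\min(\beta,0).
\end{equation}
The integrand of $\langle f,g\rangle$ is at most
$N^Ce^{-N(q+\beta^2)/4}e^{-Nb_t/2}$, where $\beta^2$ means $b_t$ throughout
$\Omega_t$. Up to a negligible error, we may therefore integrate over
$|r|,|\zeta|\le\varrho$ and omit $\chi$. After rescaling,
\[
\langle f,g\rangle=\sum_{j<l}\ep^j\int_{|r|,|\zeta|\le M}\int_0^{2\pi}
F(e^{\ep r+i\theta},\ep\zeta)\,U_j\,d\theta\,dr\,d\zeta+O(N^m\ep^l).
\]

We have no good bound for the derivatives of $F$, so we move them onto $U_j$. Put
\[
I_k(s)=\int_0^{2\pi}F(e^{s+i\theta},\ep\zeta)\,(i\d_\theta)^kU_j\,d\theta .
\]
The Cauchy--Riemann equation gives $I_k'=I_{k+1}$ for $s\le0$. For
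$0<s\le\varrho$ this holds up to a negligible error. Indeed, $\dbar\Psi$ and
$\dbar\psi$ are flat at the circle, and a derivative of $f$ costs only a factor $N$.

On the interval $-\delta\le s\le\ep r$ the function $\beta$ decreases. So
\eqref{Fbound} bounds $|F|$ there by
$CN^me^{(q_\theta(\zeta)+\ell_\theta(r,\zeta)^2)/2}$. Apply Taylor's formula to
$I_0$ at $s=-\delta$, with increment $\delta+\ep r$. Separating the powers of
$\delta$ and of $\ep r$, and integrating in $r$, we get
\[
\langle f,g\rangle=\sum_{j,k<l}\frac{\ep^j\delta^k}{k!}
\int_0^{2\pi}\!\!\int_{|\zeta|\le M}F_k\,W_j\,d\zeta\,d\theta+O(N^m\delta^l),
\]
where $F_k(\tau,\zeta)=(\tau\d_\tau)^k[F(e^{-\delta}\tau,\ep\zeta)]$.

Since $\delta\gg\varrho$, the set $\{|\tau|\le e^{-\delta/2},\ |\zeta|\le3\varrho\}$
lies in $\Omega_t$. By \eqref{Fbound}, the Cauchy estimates and
$N\delta\varrho^2\to0$, each $F_k$ satisfies the hypothesis of Step 2. Also
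$F_k(0,0)=0$ for $k\ge1$. Hence $\langle f,g\rangle=F(0,0)+O(N^m\delta^l)$.

\emph{Step 4: the correction.} Where $d\chi\neq0$ we have
$q+\beta_-^2\ge c\varrho^2$. All other terms of $\dbar g$ are supported in
$0\le\log|\tau|\le\varrho$ and are flat at the circle. So $\sup|\dbar g|_t$ is
negligible, and by Lemma~\ref{basic}(b), $g$ differs negligibly from a polynomial
$\tilde g$. Step 3 gives $\|g_y-\tilde g\|=O(N^m\delta^l)$, and
Lemma~\ref{basic}(a) gives \eqref{gy}.
\end{proof}

\subsection{Restriction to infinity}

Taking the top homogeneous part is a bijection $\Res$ from $\ecal_d$ onto the space
of forms of degree $d$ on $E$.

\begin{prop}\label{unitary}
There is a smooth positive function $\kappa(t,y,\hbar)$, with
$\kappa(t,y,0)=1/G_0(0)$, that has the following property. Give the forms on $E$
the norm
\[
\|s\|_\lambda^2=\int_E|s|_t^2\,d\lambda,\qquad
d\lambda=N^{-1/2}\kappa(t,y,1/N)\,\omega_t^n/n! .
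\]
Then $\Res$ is unitary up to $O(N^{-\infty})$. In particular, for $f\in\ecal_d$,
\begin{equation}\label{super}
f=\int_Ef(\hat y)e^{-N\psi(\hat y,y)}\,g_y\,d\lambda(y)+O(N^{-\infty})\|f\| .
\end{equation}
\end{prop}

\begin{proof}
The integral in \eqref{super} is $\Res^*\Res f$. So it suffices to arrange that
$\|\Res^*s\|^2=1+O(N^{-\infty})$ whenever $\|s\|_\lambda=1$. We have
\[
\|\Res^*s\|^2=\int_E\overline{s(y)e^{-N\psi(y,y)}}\;
\langle s,\Res g_y\rangle_\lambda\,d\lambda(y).
\]
We work in affine charts, with a partition of unity in $y$.

On $E$ we have $q=|\zeta|^2+O(|\zeta|^3)$. Insert \eqref{gy} in the inner product
and expand everything except $se^{-N\psi}$ about $y$. The mean value property on
balls then gives
\[
\langle s,\Res g_y\rangle_\lambda=\sum_{j<l}\ \sum_{|\nu|\equiv j\ (2)}
\ep^{j+|\nu|}c_{j\nu}(y)\,\d_x^\nu\big[s(x)e^{-N\psi(x,y)}\big]_{x=y}+O(N^{C-cl}).
\]
The sums are finite, and the $c_{j\nu}$ are smooth. The only term with $j=0$ is
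$c_{00}=\kappa G_0(0)$. The remainder is estimated using $\sup_E|s|_t\le N^C$.

In the outer integral, integration by parts replaces $\d_x$ by $-\d_y$, which
annihilates $s(x)\overline{s(y)}$. The derivatives then fall on smooth coefficients
and on $e^{-NK}$, where
\[
K(x,y)=\psi(x,y)-\psi(y,y)+\phi_t(y).
\]
At $x=y$ we have $\d_yK=-\d_x\psi(y,y)+\d\phi_t(y)=0$. So $|\nu|$ derivatives
produce a polynomial in $N$ of degree at most $|\nu|/2$. Since $j+|\nu|$ is even,
we obtain
\[
\|\Res^*s\|^2\sim\int_E|s|_t^2\,
\big(\kappa G_0(0)+N^{-1}e_1+N^{-2}e_2+\cdots\big)\,d\lambda .
\]
Here the $e_j$ are smooth and independent of $s$, and they may be taken real.

Changing $\kappa$ by $N^{-j}k$ changes the bracket by
$N^{-j}kG_0(0)+O(N^{-j-1})$. We can thus make the bracket equal to $1$ order by
order, and Borel's lemma provides $\kappa$.
\end{proof}

\section{Mass asymptotics}

\subsection{The orthogonal polynomials}\label{s-induction}

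We prove Theorem~\ref{WKB}, apart from the value of $|a_0|$, by induction on $m$.
The inductive statement includes uniformity and smoothness in parameters. For $m=0$
it is trivial.

Let $d=|\al|$, $t=d/N$ and $\al'=(\al_1,\dots,\al_n)$. Let $p'$ be the orthonormal
polynomial of exponent $\al'$ for the weight $\phi'_t$ and the volume form
$\kappa\,\omega_t^n/n!$. These data are admissible by Lemma~\ref{ray}(e). We apply
the inductive hypothesis with $t$ and $\hbar$ as parameters, put $\hbar=1/N$, and
expand again. So $p'$ has the form \eqref{wkb}, with torus $\La'$, phase $S'$ and
amplitude $a'$.

A monic Gram--Schmidt vector minimizes the norm on an affine subspace. A negligible
relative change of the inner product therefore changes it negligibly. By
Proposition~\ref{unitary},
\begin{equation}\label{descent}
\Res p_\al=N^{1/4}p'+O(N^{-\infty}).
\end{equation}
The leading coefficients of the two sides agree up to a negligible relative error,
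which proves (c).

By \eqref{super}, \eqref{gy} and Lemma~\ref{basic}(a),
\begin{equation}\label{integral}
p_\al(z)=N^{\frac m4+n}\int e^{N\Theta(z,y)}\,a'(y)\,\chi
\sum_{j<l}\ep^jG_j(\tau,\zeta/\ep)\,\kappa\,\frac{\omega_t^n}{n!}
+O(N^{C-cl})e^{N\phi(z)/2}.
\end{equation}
Here $(\tau,\zeta)$ are the coordinates of $z$ relative to $y$. With $\hat z=(1,z)$
and $\hat y=(0,y,1)$, the phase is
\[
\Theta(z,y)=S'(y)+\psi(\hat z,y)-\psi(\hat y,y).
\]
Its real part satisfies
\begin{equation}\label{realpart}
\phi(z)-2\Re\Theta=(\phi_t'-2\Re S')(y)+q(z,y)+\beta(z)^2 .
\end{equation}
On the support of the integrand, this vanishes exactly when $y\in\La'$ and $z$ lies
on the boundary of the leaf through $y$. That is, it vanishes when $z\in\La=\La_x$
and $y=\pi_t(z)$. Its normal Hessian along this manifold is positive definite. In
particular, $|p_\al|e^{-N\phi/2}$ is negligible at distance more than $\varrho$
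from $\La$.

Let $z_0\in\La$ and $y_0=\pi_t(z_0)$. Since $dS'=\d\phi'_t$ at $y_0$, formula
\eqref{stationary} gives $d_y\Theta=0$ at $(z_0,y_0)$. Since $dq=0$ there,
$d_z\Theta=\d\phi$. Define $S(z_0)=\Theta(z_0,y_0)$. Then $2\Re S=\phi$ and
$dS=\d\phi$ along $\La$, and $e^{NS}$ is single valued.

Put $z=z_0+\ep u$ and $y=y_0+\ep a$ in \eqref{integral}. Taylor expansion and
Gaussian integration in $a$ give
\begin{equation}\label{scaled}
p_\al(z)=N^{m/4}e^{NS(z_0)+\sqrt N\d\phi(z_0)\cdot u+k(u)}\sum_{j<l}\ep^jC_j(u)
+O(N^{m/4}\ep^l)e^{N\phi(z)/2}.
\end{equation}
Here $k$ is a quadratic form, and $C_j$ is a polynomial of parity $(-1)^j$, in
$(u,\bar u)$. Both are smooth in $z_0$ and in the parameters. The constant $C_0$ is
nonzero, because a convergent Gaussian integral never vanishes. By
\eqref{realpart}, the estimate is uniform for bounded $u$, and also for $u$ normal
to $\La$ with $|\ep u|\le\varrho$.

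The left side of \eqref{scaled} is holomorphic in $u$. Replace $(N,\al)$ by large
multiples, keeping the parameters fixed, and take limits. We see in turn that $k$
and all the $C_j$ are holomorphic.

Put $a_j(z_0)=C_{2j}(0)$. The torus $\La$ is totally real of dimension $m$. So $S$
and the $a_j$ have extensions, smooth in the parameters, whose $\dbar$ is flat on
$\La$. The function $\phi-2\Re S$ vanishes to second order on $\La$, where it has
the same Levi form $\lcal$ as $\phi$. Hence
\begin{equation}\label{profile}
(\phi-2\Re S)(z_0+u)=2\lcal(u)+O(|u|^3)\qquad(u\in iT_{z_0}\La).
\end{equation}
We cut off the $a_j$ near $\La$.

By Taylor's formula, the main term of \eqref{wkb} also has an expansion of the form
\eqref{scaled} with holomorphic coefficients. The two expansions agree to all orders
along $\La$. A holomorphic polynomial that vanishes on $T_{z_0}\La$ is zero. So the
quadratic forms agree, and then the coefficients agree one after another. This
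proves \eqref{wkb} and (a).

Finally, let $z$ run over the whole leaf through $y_0\in\La'$. By
\eqref{stationary}, $y_0$ is still the critical point. The same Gaussian integration
shows that $N^{-m/4}p_\al e^{-N\Theta(\cdot,y_0)}$ converges uniformly on the closed
leaf to a holomorphic function without zeros. The limit equals $a_0$ on the circle,
and by \eqref{descent} it equals $a_0'(y_0)$ at the center. Thus on each boundary
circle, $a_0$ is the Szeg\H o function of $|a_0|^2$ whose argument at the center is
that of $a_0'$. This is the meaning of the last sentence of (b).

\subsection{The classically allowed region and its boundary}

To sum over $\al$, we need an estimate that also covers exponents near the boundary
of $N\Delta$.

\begin{lem}\label{local}
Let $z$ range over a compact set $K\subset U$, and let $\al/N$ stay bounded. Then
$|p_\al(z)|^2e^{-N\phi(z)}$ is negligible unless $|\al/N-\mu(z)|\le C\varrho$.
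\end{lem}

\begin{proof}
Choose $0<t_1<t_2<T$ with $t_1<H(1,\cdot)<t_2$ on $K$. The degrees
$|\al|\le Nt_1$ contribute negligibly by Lemma~\ref{basic}(a). The degrees
$|\al|\ge Nt_2$ contribute at most a difference of two of the densities in
Lemma~\ref{basic}(c), which is negligible.

For the other degrees, \eqref{descent} and \eqref{super} hold for every $\al'$. By
\eqref{gy}, only $t$ within $C\varrho$ of $H(1,z)$ contribute, and only $y$ within
$C\varrho$ of the center of the leaf whose boundary contains $z$. We conclude by
induction on $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MASS} and of Theorem~\ref{WKB}(b)]
Lemmas \ref{local} and \ref{basic}(c) give (ii) in the sup norm. By the Cauchy
estimates, derivatives of order $k$ of $\Pi_{NP}$ are locally $O(N^{2m+k})$.
Interpolation then gives (ii) with all derivatives.

Let $\xi=(\al-N\mu(z))/\sqrt N$, and write $z=z_0+\ep u$ with $z_0\in\La_{\al/N}$
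and $u$ normal. To leading order $d\mu(u)=-\xi$. A normal vector is a combination
of the gradients of the $\mu_i$, and so
$2\lcal(u)=\frac12\xi\cdot\Gamma^{-1}\xi$ to leading order.

Now use \eqref{wkb} and \eqref{profile}, and expand in $x=\al/N$ about $\mu(z)$. For
the relevant $\al$ we get
\begin{equation}\label{LCLT}
|p_\al(z)|^2e^{-N\phi(z)}\sim N^{m/2}e^{-\frac12\xi\cdot\Gamma^{-1}\xi}
\big(|a_0|^2+\ep E_1(z,\xi)+\ep^2E_2(z,\xi)+\cdots\big),
\end{equation}
where the $E_j$ are polynomials in $\xi$. The sum over all $\al$ in a large simplex
is a Riemann sum of mesh $\ep$, and it equals $B_N$ up to a negligible error. Thus
$|a_0|^2(2\pi)^{m/2}(\det\Gamma)^{1/2}=B_0$, which completes Theorem~\ref{WKB}.

The Gaussian measure of the $\ep$-neighborhood of the boundary of a convex set is
$O(\ep)$. Summing \eqref{LCLT} over $NP$ therefore gives (i).

For (iii), let $V$ be the largest linear subspace of $C$, and let $v$ be a vertex of
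the smallest face containing $\mu(z)$. Up to a negligible error we may replace $NP$
by $N\mu(z)+C=Nv+C$. Choose a lattice basis adapted to the rational subspace $V$. By
Poisson summation, the sums of each term of \eqref{LCLT} along $V$ may be replaced by
integrals. This removes the shift $N(\mu(z)-v)\in V$.

What remains is a Riemann sum of a fixed Schwartz function over the lattice points
of the pointed rational cone $C/V$. That cone is a disjoint union of relatively open
unimodular cones. On each of them, the Euler--Maclaurin formula in every variable
gives an expansion in powers of $\ep$. The leading term is given by (i).
\end{proof}

\subsection{The classically forbidden region}

\begin{proof}[Proof of Theorem~\ref{TUNNEL}]
By Proposition~\ref{unitary},
\[
\sum_{|\al|=d}|p_\al(z)|_t^2=(1+O(N^{-\infty}))\int_E|g_y(z)|_t^2\,d\lambda(y).
\]
Let $z\in\Omega_t$ and $y=\pi_t(z)+\ep a$. The coordinate of $z$ relative to $y$ is
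$\zeta=-\ep Z_a(\tau)+O(\ep^2|a|^2)$. By \eqref{gy}, Laplace's method and parity,
\[
\sum_{|\al|=d}|p_\al|^2e^{-N\phi}\sim
N^{m-\frac12}e^{-Nb_t}(A_0+A_1N^{-1}+\cdots),
\]
with coefficients smooth in $(t,z)$. By \eqref{qtau},
\[
A_0=\frac{|G_0(\tau)|^2}{G_0(0)}\int e^{-q_\tau(Z_a)}\frac{da}{\pi^n}
=\frac1{2\pi|\mathcal O(\tau)|^2\sqrt D}.
\]

Now sum over the degrees $d-i$. By Lemma~\ref{basic}(a) and (F3), the terms with
$i>N^{1/4}$ are negligible relative to $e^{-Nb_t}$. For the others, (F3) gives
\[
e^{-Nb_{t-i/N}}=e^{-Nb_t}|\tau|^{2i}\exp\big(O(i^2/N)\big).
\]
The last factor and the $A_j(t-i/N,z)$ expand in powers of $1/N$, with coefficients
polynomial in $i$. Summing against $|\tau|^{2i}$ gives the expansion, with
$c_0=A_0/(1-|\tau|^2)$. Derivatives are handled by the Cauchy estimates and
interpolation, as before.
\end{proof}

\section{Distribution of zeros}

We now prove Corollary~\ref{ZEROS}. Wherever $\Pi_{NP}>0$, we have by
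\cite[Proposition~4.2]{SZ}
\[
\E Z_{f_1,\dots,f_k}=(N\omega+dd^c\log\Pi_{NP})^k .
\]
Together with Theorem~\ref{MASS}(ii), this gives the first assertion of (i).

Suppose that $P$ is a compact convex subset of $\Delta$. By Theorem~\ref{WKB},
$\Pi_{NP}$ is negligible off a compact subset of $U$. In case (I) it also decays
rapidly at infinity, by Lemma~\ref{basic}(a). Its integral is the number of lattice
points in $NP$. So Theorem~\ref{MASS}(i) gives
$\operatorname{Vol}(P)=\int_{\mu^{-1}(P)}\omega^m/m!$. Thus $\mu$ carries
$\omega^m/m!$ to Lebesgue measure, which completes (i).

Off $\acal_t$, Theorem~\ref{TUNNEL} gives
\[
\E Z_{f_1,\dots,f_m}=\big(N\omega_t+dd^c\log c_0+O(N^{-1})\big)^m .
\]
We have $\omega_t^m=0$. The product of $\omega_t^{m-1}$ with a $(1,1)$-form depends
only on the restriction of that form to the leaves, where $\log|\mathcal O|^2$ is
harmonic. This proves (ii).\qed

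\section{Examples}\label{s-examples}

\subsection{The Fubini--Study weight}

If $R=|w|^2$, then $\phi=T\log(1+|z|^2)$ up to a constant. All the discs $w_v$ are
constant, and $\mu_j=T|z_j|^2/(1+|z|^2)$ on $U=(\C^*)^m$. For the Fubini--Study
volume form, the $p_\al$ are the normalized monomials. With $T=\deg P$, the density
$\Pi_{NP}$ is the conditional Szeg\H o kernel of \cite{SZ} on the diagonal.

Here $\Gamma_{ij}=x_i\delta_{ij}-x_ix_j/T$, where $x=\mu(z)$. By
Theorem~\ref{MASS}(iii), the limiting fraction of the bulk density is $\frac12$ over
a facet of $P$ inside $\Delta$. Over a vertex inside $\Delta$, it is the solid angle
of $P$ for the metric $\Gamma^{-1}$. The leaves are lines, and $D\equiv1$.

\subsection{A twisted foliation}

Let $0<s<1$ and $\phi=(|z|^2-s\Re z\cdot z)/(1-s^2)$. Then
$\d\phi(v+s\bar v)=\bar v$. Hence
\[
w_v(\tau)=v+s\tau^2\bar v,\qquad\eta_v=\bar v,\qquad H(0,v)=|v|^2 .
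\]
On the leaf with $v=(\sqrt t,0,\dots,0)$ we read off $\sigma=s\tau^2I$, so
$D=(1-s^2|\tau|^4)^{m-1}$. The $(1,1)$-form that multiplies $\omega_t^{m-1}$ in
Corollary~\ref{ZEROS}(ii) restricts on this leaf to
\[
\left[\frac1{(1-|\tau|^2)^2}+\frac{2(m-1)s^2|\tau|^2}{(1-s^2|\tau|^4)^2}\right]
\frac{i}{2\pi}\,d\tau\wedge d\bar\tau .
\]
The second term disappears both for $m=1$ and in the invariant case $s=0$.

\end{document}
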